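\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}_\infty}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\size}{size}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{A Limit Law for the Cover Time\\ of Planar Percolation Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For simple random walk on the supercritical percolation cluster of $\Z^2$, in a square with wired boundary, we determine the fluctuations of the cover time under an inequality between two constants of the model. The inequality is verified for $3/4\le p\le 1-4\cdot10^{-6}$. The limit is a Gumbel variable with a random shift given by a subcritical Gaussian multiplicative chaos.
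\end{abstract}

\section{Introduction}

This paper concerns the time that a random walk needs to visit every vertex of a planar percolation cluster. Open each edge of $\Z^2$ independently with probability $p\in(1/2,1)$ and put $q=1-p$. We write $\omega$ for the configuration, $\PP$ for its law and $\CC$ for the infinite cluster. Let $\Omega=(0,1)^2$ and $V_N=N\Omega\cap\Z^2$. Identify all vertices of $\CC\setminus V_N$ with one vertex $o$ and delete the loops. Let $E_N$ be the edge set of this graph, and let $\tau_N$ be the number of steps that simple random walk from $o$ takes to visit all its vertices.

Two constants enter the answer. The first is the effective conductivity
\begin{equation}\label{abar}
\bar a=\inf_\psi\ \EE\sum_{i=1}^2\omega(0,e_i)\big(\delta_{i1}+\psi(\omega(e_i+\cdot))-\psi(\omega)\big)^2 ,
\end{equation}
where $\psi$ runs over local functions \cite{DFGW}. We set $g=1/(2\pi\bar a)$. The second measures the cost of a trap. Let $\Lambda_n=[-n,n]^2\cap\Z^2$, let $R_n$ be the effective resistance from $0$ to $\Z^2\setminus\Lambda_n$ through open edges, and let $\pp(t,n)=\PP(t\le R_n<\infty)$.

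\begin{thm}\label{thmA}
For each $p\in(1/2,1)$ there is $\kappa\in(0,\ln\frac1{pq}]$ such that $t^{-1}\ln\pp(t,n(t))\to-\kappa$ as $t\to\infty$, whenever $n(t)\ge t^2$ and $\ln n(t)=o(t)$.
\end{thm}

Let $G_0$ be the Dirichlet Green function of $\Omega$, normalized to have the singularity $-\ln|\xi-\eta|$. Let $X$ be the Gaussian free field with covariance $G_0$, and let $X_\ep$ be its circle averages. For $0<\gamma<2$ the measures $\ep^{\gamma^2/2}e^{\gamma X_\ep(\xi)}d\xi$ converge to the chaos $\ZZ_\gamma$ \cite{DS,Ber}. Our main result is the following.

\begin{thm}\label{thmB}
Suppose that
\begin{equation}\label{cond}
\kappa<4\pi\bar a,\qquad\text{that is,}\qquad \kappa g<2 .
\end{equation}
Let $\gamma=\sqrt{2\kappa g}$ and $b=1/\kappa+g/2$. There is a deterministic sequence $t_N=(\kappa b^2+o(1))(\ln N)^2$ such that, for $\PP$-almost every $\omega$,
\begin{equation}\label{limit}
\frac1{b\ln N}\Big(\frac{\tau_N}{2|E_N|}-t_N\Big)\ \Longrightarrow\ \mathcal G+\ln\ZZ_\gamma(\Omega)-\gamma\int_\Omega X .
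\end{equation}
Here $\mathcal G$ is independent of $X$, and $P(\mathcal G\le s)=\exp(-e^{-s})$.
\end{thm}

\begin{thm}\label{thmC}
Condition \eqref{cond} holds if $3/4\le p\le1-4\cdot10^{-6}$.
\end{thm}

Two remarks clarify the scope of these results.

\begin{remark}{\rm
The last points to be visited lie in traps, whose local resistance is about $c_*\ln N$ with $c_*=1/\kappa-g/2$. Condition \eqref{cond} says that $c_*>0$, and also that $\gamma<2$. The leading coefficient $\kappa b^2$ is then larger than the value $2g$ suggested by homogenization alone.}
\end{remark}

\begin{remark}{\rm
The centering $t_N$ is defined by the local equation \eqref{tN}; we do not find its lower order terms. We prove no limit law when $\kappa\ge4\pi\bar a$, and we do not know whether \eqref{cond} holds for $p$ near $1/2$.}
\end{remark}

For the two-dimensional torus, the leading order of the cover time was found by Dembo, Peres, Rosen and Zeitouni \cite{DPRZ}, and the next term by Belius and Kistler \cite{BK} and Abe \cite{Abe2}. Louidor and Saglietti \cite{LS} proved tightness for wired domains of $\Z^2$. Limit laws are known for tori of dimension at least three \cite{Bel} and for binary trees \cite{CLS,DRZ}; on trees the random shift is of critical type. Abe and Biskup \cite{AB} showed that the points of $\Z^2$ left unvisited at a fixed fraction of the cover time are described by subcritical chaos.

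Less is known for percolation clusters. Abe \cite{Abe1} showed that the cover time of the largest cluster in a square has order $N^2(\ln N)^2$. Schweiger and Zeitouni \cite{SZ} obtained the limit law of the maximum of the free field on $\CC$ for $p$ close to $1$, and asked what happens for other $p$. They also explained heuristically why local defects should matter when the tail of their resistance is heavier than the threshold in \eqref{cond}. Their theorem and Zhai's concentration inequality \cite{Zh} give the leading order of $\tau_N$ for $p$ close to $1$. The error in that inequality is too large to detect the fluctuations in \eqref{limit}.

The proof of Theorem \ref{thmB} starts from an expansion of the Dirichlet Green function with a very small error. We derive it from the whole-plane expansion of Dario and Gu \cite{DG}, correcting the boundary values by an exact solution of the heterogeneous equation, as is done with Dirichlet correctors in the periodic setting \cite{KLS}. The expansion allows us to replace a neighborhood of a trap by a network attached at a single vertex. We then compute the first two moments of the number of unvisited traps, conditionally on the macroscopic field of local times. The truncation follows the idea of Berestycki \cite{Ber}, the identification of the chaos by shifts of the field is in the spirit of Shamov \cite{Sh}, and the final thinning follows Belius \cite{Bel}. For Theorem \ref{thmA}, we cut a trap into cells, using Jones' traveling salesman theorem \cite{Jo}, and reconnect copies of a cell in series.

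Section 2 collects the preliminary estimates. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are proved in Sections 3, 4 and 5.

\section{Preliminaries}

Constants may depend on $p$. We use the following published facts.

\begin{itemize}
\item[(P1)] The size of a dual cluster has an exponential moment. Half-planes percolate. The probabilities that $0$ lies in a finite cluster of diameter at least $n$, and that $\Lambda_n$ misses $\CC$, are at most $Ce^{-cn}$ \cite[Chapters 6--8, 11]{Gr}.
\item[(P2)] With probability at least $1-Ce^{-cl}$, a rectangle with sides between $l$ and $4l$ has $cl$ edge-disjoint open crossings in the long direction \cite[Lemma 11.22 and its proof]{Gr}.
\item[(P3)] The probability that $0$ is connected to $\Z^2\setminus\Lambda_m$, but not by a path of length at most $Cm$, is at most $Ce^{-cm}$ \cite[Theorem 1.1]{AP}.
\item[(P4)] For $x\in\CC$ there are a function $a_x$ on $\CC$, with $a_x(x)=0$ and graph Laplacian $\delta_x$, and a number $T_x$, such that
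$$
|a_x(y)-g\ln|x-y|-T_x|\le C|x-y|^{-1/2}\quad\text{if }|x-y|\ge M_x .
$$
Moreover, $\PP(M_x\ge u)\le C\exp(-u^{c}/C)$ \cite[Theorem 2]{DG}.
\end{itemize}

Green functions are inverses of graph Laplacians with zero exterior values. Thus their diagonal entries are resistances; see \cite{LP}.

Put $L=\ln N$. Fix $K\ge3$ large, and let $B\ge14$ be a constant chosen in Section 4. Set
$$
\rho=\lceil L^K\rceil,\qquad r=\rho^{3B},\qquad V=\ln(N/r).
$$
Let $G$ be the Green function of $\CC\cap V_N$, and $G_z$ that of the open subgraph in the Euclidean ball $B(z,r)$. Let $R(x)$ be the resistance from $x$ to the complement of $x+\Lambda_\rho$. We write $\rad(\xi)\le1$ for the conformal radius of $\Omega$ at $\xi$.

\begin{prop}\label{green}
Outside an event of probability $O(N^{-20})$, the following hold for $x,y\in\CC\cap[-N,2N]^2$.
\begin{itemize}
\item[\rm(a)] $G(x,x)\le R(x)+gL+C$. If $|x-y|\ge\rho$, then $G(x,y)\le g\ln(N/|x-y|)+C$.
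\item[\rm(b)] If $x\in B(z,6\rho)$, then $G_z(x,x)=R(x)+O(\ln L)$ and $G(x,x)\le G_z(x,x)+gV+C$.
\item[\rm(c)] Let $x,y\in V_N$, and let $x$ have distance at least $\rho^{-3}N/2$ from $N\partial\Omega$. Then
\begin{align*}
G(x,y)&=G_z(x,y)+gV+g\ln\rad(z/N)+O(r^{-1/2})&&\text{if }x,y\in B(z,6\rho),\\
G(x,y)&=gG_0(x/N,y/N)+O(|x-y|^{-1/2}+N^{-1/3})&&\text{if }|x-y|\ge\rho .
\end{align*}
\end{itemize}
\end{prop}

\begin{proof}
By (P1) and (P4), we may assume that throughout $[-10N,10N]^2$ we have $M_x\le\rho$, every point is within $\rho$ of $\CC$, and finite clusters have diameter less than $\rho$. The Green function of a finite set with pole $x$ is $H-a_x$, where $H$ is the harmonic function with exterior values $a_x$. The maximum principle therefore gives
$$
R(x)=T_x+g\ln\rho+O(1),\qquad G(x,y)\le T_x+gL+C-a_x(y),
$$
where for the inequality we enlarge $V_N$ to $B(x,5N)$. For $x,y\in B(z,6\rho)$ it also gives
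$$
G_z(x,y)=T_x+g\ln r-a_x(y)+O(r^{-1/2}).
$$
This proves (a) and (b).

For (c), put $\xi=x/N$, $d=\rho^{-3}/2$ and $u=G_0(\cdot,\xi)+\ln|\cdot-\xi|$. By odd reflection of $G_0$, the function $u$ extends harmonically to the $d$-neighborhood of $\overline\Omega$. Multiply it by a cutoff and take the Laplacian. This represents $u$ on $\overline\Omega$ as $\int\ln|\cdot-\eta|\,\mu(d\eta)$, where $\mu$ has total mass $0$, has variation at most $Cd^{-3}$, and is supported at distance between $d/4$ and $d/2$ from $\Omega$. Let $[\eta]$ be a point of $\CC$ nearest to $N\eta$. The function
$$
\widetilde H(y)=T_x+gL+\int\big(a_{[\eta]}(y)-T_{[\eta]}\big)\,\mu(d\eta)
$$
is exactly harmonic in $\CC\cap V_N$. By (P4) it equals $T_x+gL+gu(y/N)+O(N^{-1/3})$. Hence it agrees with $a_x$ on $N\partial\Omega$ up to $O(N^{-1/3})$, and the maximum principle yields
$$
G(x,y)=T_x+gL+gu(y/N)-a_x(y)+O(N^{-1/3}).
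$$
Since $u(\xi)=\ln\rad(\xi)$, both formulas follow.
\end{proof}

Next we recall some facts valid for any finite network with root $o$ and Green function $G$ killed at $o$; see \cite{Sz}. Run the walk that crosses each edge at a rate equal to its conductance, until it has spent time $t$ at $o$. Let $\ell_t(v)$ be the time spent at $v$, put $\ell_t(\mu)=\int\ell_t\,d\mu$, and let $U_t$ be the set of unvisited vertices. The excursions from $o$ form a Poisson process, $E\ell_t(v)=t$, and
\begin{equation}\label{cap}
P(S\subset U_t)=e^{-t\capa S},\qquad \capa S=\langle1,(G|_S)^{-1}1\rangle .
\end{equation}
The law $P^S=P(\,\cdot\mid S\subset U_t)$ is that of the Poisson process of excursions avoiding $S$. Put
$$
h_S=1-G(\cdot,S)(G|_S)^{-1}1,\qquad G^S=G-G(\cdot,S)(G|_S)^{-1}G(S,\cdot).
$$
By Kac's moment formula, the $n$th cumulant of $\ell_t(\mu)$ under $P^S$ is
\begin{equation}\label{kac}
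n!\,t\int h_S(v_1)G^S(v_1,v_2)\cdots G^S(v_{n-1},v_n)h_S(v_n)\,d\mu^{\otimes n}.
\end{equation}

\begin{lemma}\label{tail}
Let $\mu$ be a probability measure and $m=t\int h_S^2\,d\mu$. Suppose that $\int G^S(v,\cdot)\,d\mu\le\sigma$ on the support of $\mu$. Then
$$
P^S\big(\pm(\sqrt{\ell_t(\mu)}-\sqrt m)\ge y\big)\le e^{-y^2/\sigma}\qquad(y\ge0).
$$
For $y\ge2\sigma$, the expected number of excursions contributing more than $y$ to $\ell_t(\mu)$ is at most $Ct\sigma^{-1}e^{-y/(2\sigma)}$.
\end{lemma}

\begin{proof}
The operator $G^S$ is nonnegative on $L^2(\mu)$ and has norm at most $\sigma$. For $\lambda<1/\sigma$, formula \eqref{kac} gives
$$
\ln E^Se^{\lambda\ell_t(\mu)}=t\lambda\langle h_S,(1-\lambda G^S)^{-1}h_S\rangle\le\frac{m\lambda}{1-\lambda\sigma}.
$$
Optimizing in Chernoff's inequality proves the first claim. The left side is also the expected sum of $e^{\lambda y_i}-1$ over the contributions $y_i$ of the excursions. Taking $\lambda=1/(2\sigma)$ proves the second.
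\end{proof}

\section{Large deviations of the resistance}

In this section we prove Theorem \ref{thmA}, with
$$
\kappa:=\limsup_{t\to\infty}-t^{-1}\ln\pp(t,\lceil t^2\rceil).
$$
Increasing $n$ increases $R_n$. By (P1), it can make $R_n$ infinite only with probability $O(e^{-ct^2})$. Hence $\pp(t,n(t))\ge e^{-(\kappa+o(1))t}$ once we know that $\kappa<\infty$. The main task is the upper bound.

\subsection{Connecting cells in series}

We use two kinds of \emph{cells}. A \emph{rectangle} with $m$ columns and $n$ rows has size $m+n$. Its \emph{ports} are the vertices with a neighbor outside it, and its clusters are those of the induced open subgraph. A \emph{strip} is a set
$$
P=\{(x,y)\in I\times\Z:\ |y-\lfloor\phi(x)\rfloor|\le u\},
$$
or its reflection in the diagonal, where $I$ is an interval of integers, $u$ is an integer, and $\phi$ is affine with $|\phi'|\le1$. Its size is $2u+1$, whatever its length. Its ports are the vertices in its two end columns. Its clusters are those open clusters of $I\times\Z$ that lie in $P$ together with their neighbors in $I\times\Z$.

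For a cell $P$, let $\RR(P)$ be the sum, over its clusters $Y$, of the largest resistance within $Y$ between two ports of $Y$. This variable depends only on the edges with both endpoints in $P$.

\begin{lemma}\label{wire}
We have $\kappa\le\ln\frac1{pq}$. If $0<\theta<\kappa$, then $\EE e^{\theta\RR(P)}\le e^{C_\theta\size(P)}$ for every cell $P$.
\end{lemma}

\begin{proof}
Let $P=[1,m]\times[1,n]$. Let $C_1$ and $C_2$ be the boundary cycles of $[0,m+1]\times[0,n+1]$ and $[-1,m+2]\times[-1,n+2]$. Given the configuration in $P$, we prescribe the edges around it.

For each cluster with a positive contribution, take two ports realizing it, and open one edge from each of them to $C_1$. This gives distinct terminals $z_1,\dots,z_{2k}$ on $C_1$, numbered counterclockwise from $(0,0)$. The arcs of $C_1$ from $z_{2j-1}$ to $z_{2j}$ join the clusters into disjoint loops. Select one arc in each loop, and open all the other arcs. For each selected arc, open the two edges from its ends outward to $C_2$, and close the part of $C_2$ between them. Open the rest of $C_2$, except for the edge from $\alpha=(-1,-1)$ to $\beta=(0,-1)$. Close all other edges that meet $C_1\cup C_2$. Now $\alpha$ is joined to $\beta$ through all the chosen clusters in series, so the resistance between them is at least $\RR(P)$.

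Place $\lceil t/z\rceil$ such blocks side by side, each with $\RR(P)\ge z$. Link them in series by an insulated wire in the row below them. Start the wire at the origin, and attach its other end to an infinite cluster of the half-plane on the right. For large $t$ this forces $t\le R_{\lceil t^2\rceil}<\infty$. We prescribe $O(m+n)$ edges per block, so the probability of the construction is at least $c\big(e^{-C(m+n)}\PP(\RR(P)\ge z)\big)^{\lceil t/z\rceil}$. By the definition of $\kappa$,
\begin{equation}\label{rect}
\PP(\RR(P)\ge z)\le e^{C(m+n)-\kappa z}\qquad(z>0).
\end{equation}
Take $m=n$, open a path that snakes through all the rows, and close the other edges of $P$. Letting $n\to\infty$ in \eqref{rect} gives $\kappa\le\ln\frac1{pq}$. Integrating \eqref{rect} gives the moment bound for rectangles.

For a strip $P$, stack $M$ disjoint vertical translates of it. They lie in a rectangle $P'$ with the same columns and with size at most $M(2u+1)+2|I|+1$. Their clusters are clusters of $P'$, and their ports are ports of $P'$. By independence, $(\EE e^{\theta\RR(P)})^M\le\EE e^{\theta\RR(P')}$. Let $M\to\infty$.
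\end{proof}

\subsection{Localization}

When $R_n<\infty$, let $f$ be the Green function of $\Lambda_n$ with pole $0$, extended by zero. Thus $f(0)=R_n$. Testing its equation with $\min(f,y)$ shows that the energy of $\min(f,y)$ is at most $y$. Reciprocity and Rayleigh's principle give
\begin{equation}\label{lip}
|f(u)-f(v)|\le R_Y(u,v),
\end{equation}
where $R_Y$ is the resistance in any connected open subgraph $Y$ containing $u$ and $v$.

\begin{lemma}\label{local}
Let $n>m\ge2$. Outside an event of probability $Ce^{-cm}$, the condition $R_n<\infty$ implies that $f\le C\ln n$ outside $\Lambda_m$, and that an open path $\Gamma$ of length at most $Cm$ joins $0$ to $\Z^2\setminus\Lambda_m$.
\end{lemma}

\begin{proof}
The path is given by (P3). Put $l_j=2^j\lfloor m/2\rfloor$. Consider the rectangle $[l_j,2l_j]\times[-2l_j,2l_j]$, its three rotations about $0$, and $[l_j,4l_j]\times[0,l_j]$, for all $j$ up to the first with $l_j>n$. These $O(\ln n)$ rectangles have bounded overlap. We may assume that (P2) holds in all of them.

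Let $y$ be the maximum of $f$ outside $\Lambda_m$. By the Cauchy--Schwarz inequality, each rectangle has a crossing on which the variation of $\min(f,y)$ is at most $C$ times the square root of its energy in that rectangle. The union of these crossings is connected, surrounds $0$ inside $\Lambda_m$, and reaches the set where $f=0$. If $y>0$, it meets $\{f\ge y\}$, because by the maximum principle this set connects $0$ to $\Z^2\setminus\Lambda_m$. Thus $y\le C(y\ln n)^{1/2}$.
\end{proof}

By \eqref{lip}, the conclusion implies $R_n\le Cm+C\ln n$. Taking $m$ to be a small multiple of $t$ shows that $\kappa>0$.

\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $m=\lceil At\rceil$, with $A$ so large that the exceptional event in Lemma \ref{local} has probability at most $e^{-2\kappa t}$. We work outside that event, on $\{t\le R_n<\infty\}$, and we stop $\Gamma$ when it leaves $\Lambda_m$. Fix $\delta\in(0,1/20)$. The implied constants in $O(\cdot)$ below do not depend on $\delta$.

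Write $\omega^F$ for $\omega$ with the edges of $F$ closed. For every event $\mathcal A$ we have $\PP(\omega^F\in\mathcal A)\le q^{-|F|}\PP(\mathcal A)$. Consequently, if $F$ ranges over sets of $O(t^{5/6})$ edges meeting $\Lambda_m$,
\begin{equation}\label{modify}
\PP(\omega^F\in\mathcal A\text{ for some }F)\le e^{o(t)}\,\PP(\mathcal A).
\end{equation}

\emph{Step 1: a chain of finite clusters.} Put $h=t^{2/3}$. Choose levels $y_0<\dots<y_k$ in $(C\ln n,t)$, with spacing $h$ and with $y_k-y_0=t-o(t)$. The variation of $\min(f,t)$ on the open edges meeting $\Lambda_m$ is $O(mt^{1/2})$. Averaging over a common shift of the levels, we can arrange that none of them is a value of $f$, and that the set $F$ of open edges crossing them has $O(t^{5/6})$ elements.

Follow $\Gamma$ from its last visit to $\{f>y_k\}$ until its next visit to $\{f<y_0\}$. List the clusters of $\omega^F$ met in between, and erase loops from the list. We obtain distinct clusters $Y_1,\dots,Y_j\subset\Lambda_m$ with $j\le|F|$. Consecutive ones are linked by edges of $\Gamma$, and $f$ oscillates by at most $h$ on each.

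We may assume that
\begin{equation}\label{diam}
\textstyle\sum_i\diam Y_i\le A't
\end{equation}
for a constant $A'$. Indeed, a finite cluster is surrounded by a dual circuit at least as long as its diameter, and each dual edge belongs to at most two such outer circuits. If \eqref{diam} fails, the dual clusters of some $j$ points contain at least $A't/2$ edges in total. For given points, this total is stochastically dominated under $\PP$ by a sum of $j$ independent cluster sizes. There are $e^{o(t)}$ choices of points. By (P1) and \eqref{modify}, the probability of failure is at most $e^{-2\kappa t}$ if $A'$ is large.

\emph{Step 2: the choice of a scale.} For a dyadic square $Q$, let $\beta(Q)$ be the least number such that $\Gamma\cap3Q$ lies within distance $\beta(Q)\operatorname{side}(Q)$ of a line. Jones' theorem \cite{Jo} states that
$$
\textstyle\sum_Q\beta(Q)^2\operatorname{side}(Q)\le C\operatorname{length}(\Gamma).
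$$
Let $s\in[t^{3/4},t^{7/8}]$ be a power of $2$. Call $Y_i$ \emph{large} if $\diam Y_i\ge\delta s$. Call a dyadic square of side $2s$ \emph{bent} if $\beta(Q)>\delta$. Let $n_s$ be the total number of large clusters and bent squares. By Jones' theorem and \eqref{diam}, $\sum_s sn_s=O(\delta^{-2}t)$. The number of scales tends to infinity, so we can choose $s$ with $sn_s=o(t)$.

Discard the large clusters. The remaining ones form at most $n_s+1$ \emph{runs} of consecutive clusters. Let $\omega'$ be obtained by closing all of $F$ except the links within runs. Each run $H$ is a cluster of $\omega'$ and lies within distance $\delta s$ of $\Gamma$. If $u_H$ and $v_H$ are its entrance and exit, then
\begin{equation}\label{drop}
\textstyle\sum_H|f(u_H)-f(v_H)|\ge y_k-y_0-2-n_s(h+2)=t-o(t).
\end{equation}

\emph{Step 3: a covering by cells.} Consider the $O(t/s)$ dyadic squares $Q$ of side $2s$ for which $3Q$ meets $\Gamma$. If $Q$ is not bent, take a line realizing $\beta(Q)$. After exchanging the axes if necessary, it is within $O(1)$ on $3Q$ of the graph of a function $\phi_Q(x)=(i x+i')/s$, with integers $i,i'$ and $|i|\le s$. Let $P_Q$ be the strip around this graph with $u=\lceil5\delta s\rceil$.

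Partition $\Z^2$ into squares $S$ of side $s$, using a grid shifted by $(\sigma,\sigma)$. For each $Q$ that is not bent, count the points of $P_Q\cap3Q$ in the top and bottom rows of the grid squares. Use columns instead if the axes were exchanged. The average of the total count over $\sigma\in\{0,\dots,s-1\}$ is $O(\delta t)$. Fix $\sigma$ for which it is $O(\delta t)$.

Let $S$ be a grid square within distance $\delta s$ of $\Gamma$, and let $Q$ contain its lower left corner. If $Q$ is bent, or if $S$ contains some $u_H$ or $v_H$, cut $S$ vertically into rectangles so that these points are ports. Such rectangles have total size $O(s(n_s+1))=o(t)$.

Otherwise, all vertices $(x,y)$ of runs in $S$ are within $3\delta s$ of the chosen line, and so satisfy $|y-\lfloor\phi_Q(x)\rfloor|\le u-2$. The columns of $P_Q$ contained in $S$ form a strip. The columns that meet $S$ only in part are covered by at most two rectangles of height $2u+1$, along the top and bottom of $S$. Their widths are controlled by the count above.

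The runs are now covered by $O(t^{1/4})$ disjoint cells of total size $O(\delta t)$. There are polynomially many possibilities for each cell, and hence $e^{o(t)}$ possible families.

\emph{Step 4: conclusion.} The components of a run within a cell are clusters of that cell in $\omega'$. Every edge of a run between two cells joins two ports, so there are $O(\delta t)$ such edges. Join $u_H$ to $v_H$ by a chain of distinct components. Then \eqref{lip} and \eqref{drop} give
$$
\textstyle\sum_P\RR(P)\ge t-O(\delta t)\qquad\text{in }\omega'.
$$
For a fixed family, the variables $\RR(P)$ are independent under $\PP$. By Lemma \ref{wire} and \eqref{modify},
$$
\pp(t,n(t))\le2e^{-2\kappa t}+\exp\big(-\theta t+(\theta+C_\theta)O(\delta t)+o(t)\big).
$$
Let $t\to\infty$, then $\delta\to0$, and finally $\theta\uparrow\kappa$.
\end{proof}

\section{Asymptotic behavior of the cover time}

We now prove Theorem \ref{thmB}. Recall that $c_*=b-g>0$. Fix $\delta\in(0,1)$ so that
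\begin{equation}\label{beta}
\beta:=\kappa g+(3\sqrt\kappa+1)\delta<\kappa b=1+\kappa g/2<2 .
\end{equation}
Take $B=\lceil16/\delta\rceil+6$. Take $D=C_1\ln L$, with $C_1$ so large that $e^{-\kappa D/3}\le\rho^{-B-2}$. The symbols $P$ and $E$ refer to the walk in a fixed environment. All errors are uniform in the vertices concerned.

\subsection{Traps and the centering}

By Theorem \ref{thmA} and monotonicity, there are numbers $\ep_N\to0$, with $\ep_N\ge L^{-1/4}$, such that
\begin{equation}\label{ld}
N^{-\kappa c-\ep_N}\le\PP(cL\le R(0)<\infty)\le N^{-\kappa c+\ep_N}\qquad(0\le c\le4/\kappa).
\end{equation}
Call $x$ \emph{deep} if $|R(x)-c_*L|\le\ep_N^{1/3}L$. Call a deep point $z$ a \emph{leader} if it is lexicographically first among the deep points $x$ of $B(z,10r)$, and all these points satisfy
$$
|x-z|\le6\rho,\qquad |G_z(x,x)-R(x)|\le\sqrt L .
$$
The \emph{trap} $A_z$ consists of those among them for which $G_z(x,x)$ is within $D$ of its largest value. Distinct leaders are more than $10r$ apart, and $|A_z|\le C\rho^2$.

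On the event of Proposition \ref{green}, a deep point $x$ is within $6\rho$ of a leader unless there is another deep point at distance in $(3\rho,20r]$ from it. By independence, the probability that $x$ is deep and has such a partner is at most $N^{-2\kappa c_*+o(1)}$.

Let $H_z$ be the open subgraph in $B(z,r)$, with its exterior identified to a vertex $e_z$. The \emph{reference network} is obtained by joining $e_z$ to a new root by a resistance $gV$. Let $\pi_z(t)$ be the probability that $A_z\cap U_t\ne\emptyset$ in this network. Put $\pi_z(t)=0$ if $z$ is not a leader. We define $t_N$ by
\begin{equation}\label{tN}
N^2\,\EE\,\pi_0(t_N)=1 .
\end{equation}
Write $\pi_z=\pi_z(t_N)$ and $\bar p_x=\exp(-t_N/(G_z(x,x)+gV))$. By \eqref{cap}, for every leader $z$,
\begin{equation}\label{pi}
\max_{x\in A_z}\bar p_x\le\pi_z\le C\rho^2\max_{x\in A_z}\bar p_x ,
\end{equation}
and the same inequalities hold at any other time.

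Fix $s\in\mathbb R$. From now on $t=t_N-sbL$ and $U=U_t$, and constants may depend on $s$. Let $\mathcal T$ be the set of leaders in $V_N$ at distance at least $\rho^{-3}N$ from $N\partial\Omega$.

\begin{lemma}\label{traps}
For large $N$, equation \eqref{tN} has a unique solution, and $t_N=(\kappa b^2+O(\ep_N))L^2$. For almost every $\omega$ and all large $N$, we have $G(x,x)\le CL$ on $\CC\cap V_N$, and
\begin{equation}\label{mass}
\sum_{z\in I}\pi_z=(1+O(1/L))\frac{|I|}{N^2}+O(N^{-\kappa b+o(1)})
\end{equation}
for all lattice rectangles $I\subset[-N,2N]^2$. Moreover, $P(U\subset\bigcup_{z\in\mathcal T}A_z)\to1$.
\end{lemma}

\begin{proof}
The basic identity is
\begin{equation}\label{saddle}
2-\kappa c-\frac{\kappa b^2}{g+c}=-\frac{\kappa(c-c_*)^2}{g+c}.
\end{equation}
Sort points by the value of $R(x)/L$ into intervals of length $\ep_N$. By \eqref{ld}, \eqref{pi} and \eqref{saddle}, the left side of \eqref{tN} tends to $0$ at time $(\kappa b^2+C\ep_N)L^2$, if $C$ is large. On the other hand, with probability at least $N^{-\kappa c_*-2\ep_N}$ the origin is deep, has $R(0)\ge c_*L$, and is within $6\rho$ of a leader. Hence that side tends to infinity at time $(\kappa b^2-C\ep_N)L^2$. It is continuous and strictly decreasing in time, which proves the first assertion.

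Let $Y_z\in[0,1]$ be a stationary field determined by the edges within distance $30r$ of $z$. Split $\Z^2$ into $O(r^2)$ sublattices on which its values are independent, and apply Bernstein's inequality. With probability $1-O(N^{-20})$, for all the rectangles $I$,
\begin{equation}\label{conc}
\Big|\sum_{z\in I}Y_z-|I|\,\EE Y_0\Big|\le\frac{|I|\,\EE Y_0}L+Cr^2L^3 .
\end{equation}
Since $\pi_z\le N^{-\kappa b+o(1)}$, this and the Borel--Cantelli lemma give \eqref{mass}. Similarly, \eqref{ld} shows that eventually $R(x)\le4L/\kappa$ on $\CC\cap V_N$, so that $G(x,x)\le CL$.

It remains to bound the expected number of unvisited points outside the traps of $\mathcal T$. We use \eqref{cap} and Proposition \ref{green}(a),(b). By \eqref{conc}, at most $N^{\max(2-\kappa c,0)+C\ep_N}$ points have $R(x)\ge cL$. So \eqref{saddle} shows that the points that are not deep contribute at most $N^{-c'\ep_N^{2/3}}\to0$. The deep points that are not near a leader contribute at most $N^{-\kappa c_*+o(1)}$, again by \eqref{conc}.

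A deep point near a leader $z$ is unvisited with probability at most $C\pi_z$. If it is not in $A_z$, the bound improves to $Ce^{-\kappa D/2}\pi_z$. By \eqref{mass}, the latter points contribute $O(\rho^2e^{-\kappa D/2})$. The leaders close to $N\partial\Omega$ contribute $O(\rho^2\rho^{-3})$.
\end{proof}

Fix an environment for which Lemma \ref{traps} holds, and for which the conclusions of Proposition \ref{green} hold for all large $N$. If $z\in\mathcal T$ and $x\in A_z$, then $G(x,x)=(b+o(1))L$, and Proposition \ref{green}(c) gives
\begin{equation}\label{px}
p_x:=P(x\in U)=\bar p_x\,e^{s+o(1)}\rad(z/N)^{\gamma^2/2+o(1)}.
\end{equation}
We study the point process of traps that are not yet covered:
\begin{equation}\label{Xi}
\Xi_N=\sum_{z\in\mathcal T}1_{\{A_z\cap U\ne\emptyset\}}\,\delta_{z/N}
=\sum_{z\in\mathcal T}\sum_{x\in A_z}1_{\{x\in U\}}w_x\,\delta_{z/N},\qquad w_x=\frac1{|A_z\cap U|}.
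\end{equation}
Let $\theta_x$ be the conditional mean of $w_x$, given that $x$ is unvisited, in the reference network at time $t_N$. Then
\begin{equation}\label{theta}
\pi_z=\sum_{x\in A_z}\theta_x\bar p_x,\qquad\theta_x\ge c\rho^{-2}.
\end{equation}

\subsection{The walk conditioned to avoid one or two points}

Call $S$ \emph{admissible} if $S=\{x\}$ or $S=\{x,y\}$, where $x\in A_z$, $y\in A_{z'}$, $z,z'\in\mathcal T$ and $|z-z'|\ge N\rho^{-B}$. Put $W=\prod_{x\in S}w_x$ and $\Theta=\prod_{x\in S}\theta_x$, so that $\Theta\ge c\rho^{-4}$. For $x\in A_z$, let $J_x$ be the set of $v\in A_z$ whose resistance from $x$ in $H_z$ is at most $4D$. Let $\Pi_1$ be the set of excursions that meet $\bigcup_{x\in S}J_x$. Under $P^S$ it is independent of the other excursions.

The weights $\theta_x$ may be very small, so the next lemma has to control relative errors.

\begin{lemma}\label{weights}
If $S$ is admissible, then $E^SW=(1+o(1))\Theta$. Let $\mu$ be a probability measure with $\int G(v,\cdot)\,d\mu\le C\ln L$ on its support. Outside an event of $P^S$-probability $O(\rho^{-B})$:
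\begin{itemize}
\item[\rm(i)] for each $x\in S$, the unvisited part of its trap lies in $J_x$, so that $W$ equals a function of $\Pi_1$;
\item[\rm(ii)] the excursions of $\Pi_1$ contribute at most $(\ln L)^6$ to $\ell_t(\mu)$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The local network.} Consider $H_z$, rooted at $e_z$, conditioned on $x$ being unvisited at time $l$. Suppose that $l/G_z(x,x)^2=\kappa+o(1)$. For $v\in A_z$, put
$$
d=G_z(x,x)-G_z(x,v),\qquad d'=G_z(v,v)-G_z(x,v).
$$
Then $|d-d'|\le D$, and $d+d'$ is the resistance between $x$ and $v$. If $v\notin J_x$,
$$
\capa\{x,v\}-\capa\{x\}\ge\frac{d^2}{(d+d')\,G_z(x,x)^2}\ge\frac D{2\,G_z(x,x)^2}.
$$
By \eqref{cap} and the choice of $D$, all of $A_z\setminus J_x$ is visited, except with probability $O(\rho^{-B})$.

The equilibrium potential of $J_x$ equals $1$ at $x$. Therefore
\begin{equation}\label{capJ}
\capa J_x\le(G_z(x,x)-4D)^{-1}=\capa\{x\}+O(D/L^2).
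\end{equation}
The number of excursions meeting $J_x$ is thus Poisson with mean $O(D)$. It exceeds $D^2$ with probability $O(\rho^{-B})$. If $l$ is multiplied by $1+O(L^{-1/3})$, the likelihood of any configuration of at most $D^2$ such excursions is multiplied by $1+o(1)$. Since $w_x\ge c\rho^{-2}$, the conditional mean of $w_x$ is also multiplied by $1+o(1)$.

\emph{A model network.} We treat $S=\{x,y\}$; for one point, omit the second trap. Join $e_z$, $e_{z'}$ and a root by a network whose Green matrix has diagonal entries
$$
gV+g\ln\rad(z/N),\qquad gV+g\ln\rad(z'/N),
$$
and off-diagonal entry $gG_0(z/N,z'/N)$. Such a network exists, because the off-diagonal entry is nonnegative and smaller than the diagonal ones. This matrix differs from $gV$ times the identity by $O(\ln L)$.

Condition on $S$ being unvisited. Given the local times at $e_z$ and $e_{z'}$, the excursions into $H_z$ and $H_{z'}$ are independent and have the laws just studied. Apply Lemma \ref{tail} with $\mu=\delta_{e_z}$ and $y=L^{3/5}$. Except with probability $2e^{-cL^{1/5}}$,
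$$
\ell_t(e_z)=(1+O(L^{-2/5}))\,t_N\Big(\frac{G_z(x,x)}{G_z(x,x)+gV}\Big)^2 .
$$
The same holds at $e_{z'}$, and also in the reference networks. Hence (i) and the formula for $E^SW$ hold in the model.

\emph{Comparison with the cluster.} Let $A=A_z\cup A_{z'}$. By Proposition \ref{green}(c), the true and model Green matrices on $A$ differ entrywise by $O(r^{-1/2})$. Their inverses give the jump rates of the two walks observed on $A\cup\{o\}$. These inverses are Schur complements of Laplacians, and the vertices of $A$ have degree at most $4$, so their norms are at most $8$. By the resolvent identity, the absolute differences of all jump rates add up to $O(|A|^3r^{-1/2})$.

Each vertex has mean occupation time $t$. Couple excursions until their first discrepancy. This shows that the two excursion intensities differ in total variation by $O(t\rho^6r^{-1/2})=O(\rho^{-B})$. The bound persists after restriction to excursions avoiding $S$. Both conclusions therefore pass to the true graph.

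Finally, \eqref{capJ} holds in the true graph with the same error term. So $|\Pi_1|\le D^2$, except with probability $O(\rho^{-B})$. By Lemma \ref{tail}, the probability that any excursion contributes more than $D^3$ to $\ell_t(\mu)$ is also $O(\rho^{-B})$. This proves (ii).
\end{proof}

Let $\mu_N$ be the probability measure on $\CC\cap V_N$ proportional to the degree. By the ergodic theorem we may assume that $\mu_N(v)\le CN^{-2}$, and that the rescaled measures converge weakly to Lebesgue measure on $\Omega$. For polynomials $f$ with rational coefficients, define
$$
X_N(f)=\frac1{\gamma bL}\int f(v/N)\,(t-\ell_t(v))\,\mu_N(dv).
$$
We regard $X_N$ and $X$ as random sequences indexed by these $f$. These coordinates determine $X$.

\begin{lemma}\label{clt}
Under $P$, we have $X_N\Rightarrow X$. Suppose that $S$ is admissible and that its points, divided by $N$, converge to distinct points $\xi_i\in\Omega$. Then, for bounded continuous $F$,
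$$
\Theta^{-1}E^S[WF(X_N)]\to EF\Big(X+\gamma\sum_iG_0(\cdot,\xi_i)\Big).
$$
If $S=\{x,y\}$, then also $P(S\subset U)/(p_xp_y)\to\exp(\gamma^2G_0(\xi_1,\xi_2))$.
\end{lemma}

\begin{proof}
By Proposition \ref{green}(a) and the bound $G\le CL$, the integrals $\int G(v,\cdot)^2d\mu_N$ are uniformly bounded. We may thus pass to the limit in \eqref{kac}, using Proposition \ref{green}(c). In $L^1(\mu_N)$,
$$
1-h_S^2=\frac2{bL}\sum_{x\in S}G(\cdot,x)+o(1/L),
$$
and $2tg/(\gamma bL)^2\to1$. So under $P^S$ the mean of $X_N(f)$ tends to $\gamma\sum_i\int fG_0(\cdot,\xi_i)$, and its variance tends to $\iint fG_0f$. Its $n$th cumulant is $O(L^{2-n})$. This proves convergence without the weight $W$, also for $S=\emptyset$.

By Lemma \ref{weights}, outside an event of probability $o(\Theta)$, the weight is a function of $\Pi_1$, and deleting $\Pi_1$ changes $X_N(f)$ by $o(1)$. Independence gives the weighted statement. The last assertion follows from
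$$
\capa\{x,y\}=\capa\{x\}+\capa\{y\}-\frac{2G(x,y)}{G(x,x)G(y,y)}+O(L^{-3}).\qedhere
$$
\end{proof}

\subsection{Close pairs of traps}

\begin{lemma}\label{pairs}
The total masses of $\Xi_N$ are uniformly integrable, and
$$
\lim_{\eta\to0}\limsup_{N\to\infty}P(\Xi_N\text{ has two points at distance less than }\eta)=0 .
$$
\end{lemma}

\begin{proof}
By \eqref{mass}--\eqref{theta} and Lemma \ref{weights}, the expected mass of $\Xi_N$ is bounded. The expected mass within distance $d_0$ of $\partial\Omega$ is $O(d_0)+o(1)$. We fix $d_0>0$ and discard the corresponding traps. Constants below may depend on $d_0$.

Let $x$ belong to a remaining trap, and let $k_0\le k\le V$ be an integer, with $k_0$ large. Take $\lceil L^2\rceil$ equally spaced points on the circle of radius $Ne^{-k}$ about $x$, and move each to a nearest point of $\CC$. Let $\mu_{x,k}$ be the uniform measure on them. By Proposition \ref{green}, on its support,
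\begin{equation}\label{circle}
G(v,x)=gk+O(1),\qquad\int G(v,\cdot)\,d\mu_{x,k}\le gk+C .
\end{equation}
Let $\mathcal E_x$ be the event that
\begin{equation}\label{barrier}
\sqrt{\ell_t(\mu_{x,k})}\ge\sqrt t\Big(1-\frac{gk}{G(x,x)}\Big)-\delta k
\end{equation}
for all these $k$. Lemma \ref{tail} gives $P^{\{x\}}(\mathcal E_x^c)\le Ce^{-ck_0}$. Adding excursions increases $w_x$ and decreases $1_{\mathcal E_x^c}$. Harris' inequality for Poisson processes then yields
$$
E^{\{x\}}[w_x;\mathcal E_x^c]\le Ce^{-ck_0}\theta_x .
$$
Let $\Xi_N'$ be obtained from \eqref{Xi} by keeping the remaining traps and inserting $1_{\mathcal E_x}$. The expected mass of $\Xi_N-\Xi_N'$ is as small as we wish, if we take $d_0$ small and then $k_0$ and $N$ large.

Let $x,y$ lie in different traps, and put $S=\{x,y\}$. Define $k$ by $2|x-y|<Ne^{-k}\le2e|x-y|$, so that $k\le V$. We claim that, if $k\ge k_0$,
\begin{equation}\label{pair}
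E[w_xw_y;\ S\subset U,\ \mathcal E_x]\le C\,\theta_x\theta_y\,p_xp_y\,e^{\beta k}.
\end{equation}
Put $\alpha=gk/(bL)\le g/b<1$ and $\sigma=gk(1-\alpha)/(1+\alpha)$. Both $G(x,y)$ and the values of $G(\cdot,y)$ on the support of $\mu_{x,k}$ equal $gk+O(1)$. Invert the $2\times2$ matrix $G|_S$ and use \eqref{circle}. Up to errors $o(1)k+O(1)$, on that support,
$$
\ln\frac{P(S\subset U)}{p_xp_y}=\frac{2\kappa gk}{1+\alpha},\qquad
\sqrt t\,h_S=\sqrt t\,\frac{1-\alpha}{1+\alpha},\qquad
\int G^S(v,\cdot)\,d\mu_{x,k}\le\sigma .
$$
Up to the same errors, the right side of \eqref{barrier} exceeds $\sqrt t\,h_S$ by $\sqrt\kappa\,\sigma-\delta k$. Let $\mathcal E'$ be the event that \eqref{barrier} holds at this one $k$, with its right side reduced by $1$. Since $2\kappa gk/(1+\alpha)-\kappa\sigma=\kappa gk$, Lemma \ref{tail} gives
\begin{equation}\label{unweighted}
P(S\subset U)\,P^S(\mathcal E')\le Cp_xp_y\,e^{(\kappa g+3\sqrt\kappa\,\delta)k}.
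\end{equation}

If $e^{\delta k}\ge\rho^4$, then $w_xw_y\le1\le Ce^{\delta k}\Theta$, and \eqref{pair} follows. Otherwise $S$ is admissible and $k=O(\ln L)$. By Lemma \ref{weights} and the independence of $\Pi_1$ from the other excursions,
$$
E^S[W;\mathcal E_x]\le C\Theta\,P^S(\mathcal E')+O(\rho^{-B}).
$$
Here $P(S\subset U)\le Ce^{4k}p_xp_y$ and $e^{4k}\rho^{-B}\le\rho^{-6}\le C\Theta$. So \eqref{unweighted} proves \eqref{pair} in this case too.

Sum \eqref{pair} using \eqref{px}, \eqref{theta} and \eqref{mass}. For small $\eta$, the expected product mass of pairs of distinct atoms of $\Xi_N'$ at distance less than $\eta$ is at most
$$
C\sum_{\ln(1/\eta)-C\le k\le L}e^{\beta k}\big(e^{-2k}+N^{-\kappa b+o(1)}\big)\le C\eta^{2-\beta}+o(1),
$$
by \eqref{beta}. More distant pairs are admissible and have a bounded contribution. The atoms have mass at most $1$. Thus the total mass of $\Xi_N'$ is bounded in $L^2$, which proves uniform integrability.

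If $\Xi_N$ has two close points, then either both have $\Xi_N'$-mass at least $1/2$, or $\Xi_N-\Xi_N'$ has mass at least $1/2$. Markov's inequality completes the proof.
\end{proof}

\subsection{Identification of the limit}

Let $m(d\xi)=\rad(\xi)^{\gamma^2/2}d\xi$. We use the Cameron--Martin identity for the chaos \cite{DS,Sh}: for measurable $F\ge0$,
\begin{equation}\label{rooted}
E\int F(\xi,X)\,\ZZ_\gamma(d\xi)=\int EF(\xi,X+\gamma G_0(\cdot,\xi))\,m(d\xi).
\end{equation}
The shift on the right multiplies the chaos by $e^{\gamma^2G_0(\cdot,\xi)}$.

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $(\Xi,X)$ be a subsequential limit of $(\Xi_N,X_N)$. By Lemma \ref{pairs} and its proof, $\Xi$ is a finite simple point process in $\Omega$. Put $n=\Xi(\Omega)$ and $Z=\ZZ_\gamma(\Omega)$.

By \eqref{mass}, the measures $\sum_{z\in\mathcal T}\pi_z\delta_{z/N}$ converge to Lebesgue measure. Combine \eqref{px}--\eqref{theta}, Lemma \ref{clt} and uniform integrability. For bounded continuous $F$, we obtain
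$$
E[nF(X)]=e^s\int EF(X+\gamma G_0(\cdot,\xi))\,m(d\xi).
$$
By \eqref{rooted}, this means that $E[n\mid X]=e^sZ$.

Next let $F\ge0$, and let $\varphi\ge0$ be continuous with compact support in $\Omega^2$ minus the diagonal. The two-point case of Lemma \ref{clt}, Fatou's lemma, and two applications of \eqref{rooted} give
$$
E\Big[F(X)\iint\varphi\,d\Xi\,d\Xi\Big]\le e^{2s}E\Big[F(X)\iint\varphi\,d\ZZ_\gamma\,d\ZZ_\gamma\Big].
$$
Since $\Xi$ is simple, it follows that $E[n(n-1)\mid X]\le e^{2s}Z^2$. Thus $\operatorname{Var}(n\mid X)\le e^sZ$, and
\begin{equation}\label{L1}
E|e^{-s}n-Z|\le e^{-s/2}(EZ)^{1/2}.
\end{equation}

Now fix $u>-s$ and continue the walk until root time $t_N+ubL$. By Lemmas \ref{traps}, \ref{weights} and \ref{pairs}, except with arbitrarily small probability, $U$ consists of a bounded number of pieces $U_i$, one for each point of $\Xi_N$. They are at mutual distances at least $\eta N$ for some $\eta>0$, and each lies in a set $J_x$ with $x\in U_i$.

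By \eqref{capJ} in the true graph, $\capa U_i=(1+o(1))/(bL)$. So the number of new excursions meeting $U_i$ is Poisson with mean $s+u+o(1)$. From one piece, the probability of reaching another before $o$ is $O(1/L)$. These Poisson variables are therefore asymptotically independent.

An excursion that reaches $v\in U_i$ visits all of $U_i$ with probability $1-o(1)$. Indeed, it accumulates local time $\sqrt L$ at $v$ before returning to $o$, except with probability $O(L^{-1/2})$. Every other point of $U_i$ has resistance at most $9D$ from $v$. The probability that the walk misses one of them during that local time is at most $C\rho^2e^{-\sqrt L/(9D)}$.

Let $t_{\rm cov}$ be the root time at which the graph is covered. We have shown that, given the walk up to root time $t$, the probability of $\{t_{\rm cov}\le t_N+ubL\}$ equals
$$
(1-e^{-s-u})^{\Xi_N(\Omega)}+o(1)
$$
in probability. By \eqref{kac}, changing $s$ changes $X_N(1)$ by $o(1)$ in probability. Let $N\to\infty$ and then $s\to\infty$, using \eqref{L1}. For bounded continuous $F$ on $\mathbb R$,
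$$
E[F(X_N(1));\ t_{\rm cov}\le t_N+ubL]\to E\big[F(X(1))\exp(-e^{-u}Z)\big].
$$
As $0<Z<\infty$ almost surely, this says that
\begin{equation}\label{joint}
\Big(\frac{t_{\rm cov}-t_N}{bL},\,X_N(1)\Big)\Longrightarrow\Big(\mathcal G+\ln Z,\ \int_\Omega X\Big).
\end{equation}

It remains to count steps. The number of jumps made by root time $t'=t_N+ubL$ has compensator $\sum_v\deg(v)\ell_{t'}(v)$, and differs from it by $O(NL)$ in $L^2$. Since $\deg(o)=O(N)$, this number divided by $2|E_N|$ equals
$$
t'-\gamma bL\,X_N(1)+o(L)
$$
in probability. The number of jumps is monotone in $u$, so the error is uniform for bounded $u$. By the tightness in \eqref{joint}, we may apply this on both sides of $t_{\rm cov}$. This gives \eqref{limit}.
\end{proof}

\section{An explicit bound for the conductivity}

To prove Theorem \ref{thmC}, we compare the bound $\kappa\le\ln\frac1{pq}$ with the following estimate.

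\begin{lemma}\label{cond-bound}
Let $q\le1/4$ and $\phi=q(1+1.6q)/(1-q)$. Then
$$
\frac1{\bar a}\le\frac1p+4p\min\Big\{\frac{\phi(1+\phi)}{(1-\phi)^2},\ \frac14+\frac{2\phi^2}{(1-\phi)^2}\Big\}.
$$
\end{lemma}

\begin{proof}
For a dual vertex $x$, let $F(x)$ be the largest second coordinate in its dual cluster, and put $H(x)=F(x)-x_2$. We first show that $\PP(H\ge n)\le\phi^n$.

Consider a self-avoiding path stopped when it first rises one unit above its starting point. Its vertical steps form a downward Dyck path of some length $2k$, followed by one upward step. A straight horizontal run, possibly empty, precedes each vertical step. If $k\ge1$, the run at the first turn from down to up is nonempty. Give each edge weight $q$, and put $z=q(1+q)/(1-q)\le5/12$. The total weight of these paths is at most
$$
z+\frac{2q^2}{1-q}\sum_{k\ge1}\frac1{k+1}\binom{2k}kz^{2k}\le z+\frac{0.6\,q^2}{1-q}=\phi .
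$$
Splitting a path at its first visits to successive heights proves the tail bound. Hence the two expressions in the minimum bound $\EE H^2$ and $\frac14+\EE H(H-1)$.

The differences of $F$ across primal edges define a stationary divergence-free flow $j$. It vanishes on closed edges and has mean $e_1$. Its expected pairing with the gradient field in \eqref{abar} equals $1$ for every $\psi$. The Cauchy--Schwarz inequality gives $1/\bar a\le\sum_i\EE j(0,e_i)^2$.

Condition on $(0,e_i)$ being open. The flow through this edge then has mean $\delta_{i1}/p$. By Harris' inequality, the two values of $F$ on its sides are positively correlated. The conditioning decreases $H$ stochastically. As $H^2$ and $(H-\frac12)^2$ are nondecreasing on the nonnegative integers, each of the two variances is at most the stated minimum. Summing over $i$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
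The conductivity is nondecreasing in $p$. To see this, obtain $\omega'$ from $\omega$ by independent deletions, replace $\psi$ in \eqref{abar} by $\EE[\psi\mid\omega']$, and use Jensen's inequality. On each interval below we may therefore apply Lemma \ref{cond-bound} at the right endpoint, and bound $\ln\frac1{pq}$ at the left endpoint.
$$
\begin{array}{c|c|c}
q&\text{bound for }1/\bar a&\text{bound for }\kappa\\ \hline
{[4\cdot10^{-6},\,10^{-3}]}&1.006&12.43\\
{[10^{-3},\,0.1]}&1.802&6.91\\
{[0.1,\,0.2]}&4.38&2.41\\
{[0.2,\,0.25]}&6.68&1.84
\end{array}
$$
In every row the product is less than $12.51<4\pi$.
\end{proof}

\end{document}
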